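\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathsf i}
\newcommand{\e}{\mathbf e}
\newcommand{\J}{\mathbf J}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}

\title[Reciprocity and a volume bound for Kashaev invariants]{A reciprocity law for cyclic dilogarithm sums and a volume lower bound for all hyperbolic links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zagier's quantum modularity conjecture predicts that the Kashaev invariant of a hyperbolic knot is multiplied by about $\exp(x\Vol/2\pi)$ when the root of unity $e^{2\pi\ii x}$ is replaced by $e^{2\pi\ii x/(cx+1)}$.
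For every hyperbolic link we prove the lower bound, with this constant, for at least one $c$ from a fixed finite list.
In particular the hyperbolic volume bounds the growth rate from below for a set of integers $c$ with bounded gaps.
We do not show that this set contains $c=1$, which is the case of Kashaev's volume conjecture.
The proof uses no saddle point approximation.
It rests on a reciprocity law for cyclic sums of quantum dilogarithms whose coefficients are made exponentially small by an angle structure.
\end{abstract}

\maketitle

\section{Introduction}

Let $J_{L,M}(q)$ be the $M$th colored Jones polynomial of a link $L\subset S^3$, normalized to be $1$ on the unknot. For a fraction $N/M$ in lowest terms put
\[
\J_L(N/M)=J_{L,M}(e^{2\pi\ii N/M}).
\]
We only use its absolute value, which does not depend on a square root of $q$.
By \cite{MM} the number $\J_L(1/M)$ is the \emph{Kashaev invariant} $\langle L\rangle_M$, and the other values with denominator $M$ are its Galois conjugates.

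Suppose that $S^3\setminus L$ is hyperbolic, with volume $\Vol(L)$.
Kashaev's volume conjecture \cite{K97} says that $|\langle L\rangle_M|$ grows like $\exp(M\Vol(L)/2\pi)$.
Zagier \cite{Z} saw that this is one case of a modular transformation law. For a hyperbolic knot and any integer $c\ge1$ his conjecture predicts that
\begin{equation}\label{eq:zagier}
\left|\J_L\Big(\frac{x}{cx+1}\Big)\right|
=x^{O(1)}\exp\Big(\frac{\Vol(L)}{2\pi}\,x\Big)\,|\J_L(x)|
\end{equation}
as $x\to\infty$ through rationals of bounded denominator. The volume conjecture corresponds to $c=1$ and $x\in\Z$.

The published proofs of such statements treat particular links, for example Whitehead chains \cite{vdV} and knots with at most seven crossings \cite{O,BD}.
In general the invariant is a sum of many oscillating terms, and it is exponentially smaller than the largest of them.
A lower bound has to show that the cancellation stops at the volume. The usual way to do so is to find a suitable contour of integration for each link separately.

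\subsection{The main result}

We obtain the lower bound in \eqref{eq:zagier} for all hyperbolic links, at the price of a finite ambiguity in $c$.

\begin{theorem}\label{thm:main}
For every hyperbolic link $L\subset S^3$ there is an integer $n$ with the following property.
Given even integers $c_0<\dots<c_n$, let $D=\{c_j-c_i: i<j\}$. Then there is a constant $C$ such that
\begin{equation}\label{eq:main}
\max_{c\in D}\left|\J_L\Big(\frac{x}{cx+1}\Big)\right|
\ge x^{-C}\exp\Big(\frac{\Vol(L)}{2\pi}\,x\Big)\,|\J_L(x)|
\end{equation}
for every rational $x\ge C$ with even numerator.
\end{theorem}

For instance we may take $D=\{2,4,\dots,2n\}$.
The denominator of $x$ need not be bounded, and we do not assume that the link complement has a geometric triangulation.
When $x$ is an integer $\J_L(x)=1$, so \eqref{eq:main} is an unconditional lower bound. Define
\[
v_c(L)=\limsup_{N\to\infty}\frac{2\pi}{N}\log\left|\J_L\Big(\frac{N}{cN+1}\Big)\right|.
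\]
Conjecturally $v_c(L)=\Vol(L)$.

\begin{corollary}\label{cor:main}
Let $L$ be a hyperbolic link.
\begin{enumerate}
\item[(a)] The set of integers $c\ge1$ with $v_c(L)\ge\Vol(L)$ is infinite and has bounded gaps.
\item[(b)] For some $\delta>0$ and all $M$ in a set of positive lower density, $\langle L\rangle_M$ has a Galois conjugate of absolute value at least $e^{\delta M}$.
\item[(c)] If $L$ is a knot with the same Kashaev invariants as the figure-eight knot, then $L$ is the figure-eight knot.
\end{enumerate}
\end{corollary}

The constant $\Vol(L)/2\pi$ cannot be increased, because Zagier's conjecture holds for the knots treated in \cite{BD}.
Two things are \emph{not} proved here. We give no upper bound, and we cannot name a particular $c$ that works. Thus the lower bound for $c=1$ remains open.

\subsection{Reciprocity for cyclic sums}

McPhail-Snyder \cite{MS} removes the phase ambiguity in Baxter's identity by viewing the cyclic dilogarithm of order $N$ as a restriction of Faddeev's meromorphic function with parameter $\hbar=1/N$.
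We make the same lift for an entire state sum $Z$ and then let $\hbar$ vary.
At $\hbar=M/N$ the lifted summand has two periods, which see roots of unity of orders $M$ and $N$. Comparing them gives, up to an elementary factor, an identity
\begin{equation}\label{eq:sketch}
Z(1/\hbar)=\sum_{a\in A}I_a(\hbar)\,T_a(\hbar)
\end{equation}
(Theorem~\ref{thm:reciprocity}). The set $A$ is finite and independent of $\hbar$. The $T_a$ are finite sums and are \emph{periodic} in $\hbar$. The $I_a$ are integrals and are \emph{analytic} in $\hbar>0$.
Given an angle structure of volume $V$, the triangle inequality bounds the $I_a$ by about $e^{-V/2\pi\hbar}$ as $\hbar\to0$.

At $\hbar=1/N$ the left side of \eqref{eq:sketch} is $1$, so some $T_a$ must be exponentially large.
The $T_a$ need not be link invariants, but we can eliminate them. Any $|A|+1$ translates of the vector $(I_a)$ are linearly dependent, and periodicity turns such a dependence into a relation among values of $Z$.

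To apply this we need a state sum for the Kashaev invariant that carries an angle structure of full volume. In Section~\ref{sec:links} we build one from the Ford spine of the link complement.

\subsection{Related work and future directions}

Identity \eqref{eq:sketch} extends the Landsberg--Schaar formula for Gauss sums. Its closest relative is the evaluation of one-dimensional state integrals at rational points by Garoufalidis and Kashaev \cite{GK}.
The picture of a finite-rank analytic cocycle acting on \emph{descendants} such as our $T_a$ is due to Garoufalidis and Zagier \cite{GZ}.
The link between angle structures and the decay of state integrals goes back to Andersen and Kashaev \cite{AK}; see also \cite{BAGP,BAW}.
Poisson summation is used to study cyclic sums in \cite{O,MSstate,BBA}, where it leads to a saddle point problem.
The new steps here are to deduce growth of the sums from decay of the integrals, to eliminate the descendants, and to construct the triangulations of Section~\ref{sec:bricks}.

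To reach $c=1$ by this method one would need to compare growth rates at different rational points.
It would also be interesting to apply Theorem~\ref{thm:sums} to invariants with nontrivial holonomy.

\subsection*{Notation}

We write $\e(x)=e^{2\pi\ii x}$ and $(x;q)_k=\prod_{j=0}^{k-1}(1-xq^j)$.
For $y\in\R^r$ we put $|y|=\sum|y_i|$, and $e_1,\dots,e_r$ is the standard basis.
The letter $C$ denotes constants that may change from line to line, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

\section{Facts about the quantum dilogarithm}

\subsection{Definitions}

Faddeev's function \cite{FKV} is the meromorphic continuation of
\[
\Phi_b(z)=\exp\int_{\R+\ii0}\frac{e^{-2\ii zw}}{4\sinh(bw)\sinh(w/b)}\,\frac{dw}{w},\qquad \Re b>0.
\]
It satisfies $\Phi_b(z)\Phi_b(-z)=\Phi_b(0)^2e^{\pi\ii z^2}$ and tends to $1$ as $\Re z\to-\infty$. The limit is uniform for bounded $\Im z$ and for $b$ near a given positive number.
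Put $\hbar=b^2$, $c_b=\ii(b+b^{-1})/2$ and
\[
f_{1}(\zeta)=\frac1{\Phi_b(\ii b\zeta-c_b)},\qquad f_{-1}(\zeta)=\Phi_b(c_b-\ii b\zeta),\qquad f_0(\zeta)=1.
\]
For $\hbar=1/N$ the function $\varphi$ of \cite{MS} is $f_1(1)/f_1(\zeta+1)$.
The next statement restates standard properties of $\Phi_b$; see \cite[Appendix A]{AK}.

\begin{proposition}\label{prop:faddeev}
Let $s=\pm1$. The poles of $f_s$ are the points $-m-m'/\hbar$ and its zeros are the points $1+m+(1+m')/\hbar$, where $m,m'\in\Z_{\ge0}$. We have
\begin{equation}\label{eq:recurrence}
f_s(\zeta+1)=(1-\e(s\hbar\zeta))f_s(\zeta),\qquad f_s(\zeta+1/\hbar)=(1-\e(s\zeta))f_s(\zeta).
\end{equation}
Conjugating both $b$ and $\zeta$ turns $f_s$ into $\overline{f_{-s}}$. In particular
$\overline{f_s(\zeta)}\,f_s(1+1/\hbar-\bar\zeta)=1$ for real $b$.
\end{proposition}

For real $b$ it follows that $|f_s|=1$ on the line $\Re\zeta=(1+1/\hbar)/2$, and that
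\begin{equation}\label{eq:axis}
|f_s(\zeta)|^{-2}=|1-\e(s\hbar\zeta)|\,|1-\e(s\zeta)|\qquad\text{for }\zeta\in\ii\R\setminus\{0\}.
\end{equation}

\subsection{A bound by the volume of a tetrahedron}

Let $\theta=(\theta_0,\theta_1,\theta_2)$ be nonnegative numbers with sum $\pi$. Write $\vol(\theta)$ for the volume of the ideal hyperbolic tetrahedron with these dihedral angles. It is continuous in $\theta$ and vanishes if some $\theta_j$ does.
Estimates like the following are familiar for positive angles. We give a proof because we also need zero angles.

\begin{lemma}\label{lem:tetrahedron}
For $s=\pm1$, $1/2\le t\le4$ and $y\in\R$ put
\[
g=e^{-s\theta_1y/b}\,f_s\Big(\frac{\theta_0}{2\pi\hbar}+t+\frac{\ii y}{b}\Big).
\]
There is an absolute constant $\kappa_0$ such that the following hold uniformly in $t$ and $y$.
\begin{enumerate}
\item[(a)] Every $b_0>0$ has a complex neighborhood on which $g$ is holomorphic in $b$ and $|g|\le C(b_0)e^{\kappa_0b_0|y|}$.
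\item[(b)] If $0<\hbar\le1/6$ then $|g|\le \hbar^{-C}\exp(-\vol(\theta)/2\pi\hbar+\kappa_0b|y|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conjugation we may take $s=1$. Let $\zeta$ be the argument of $f_1$.

(a) We have $\Re(b\zeta)>0$, so there are no poles. The argument of $\Phi_b$ is $-y+\ii\eta$, where $\eta=(\theta_0-\pi)/2\pi b+b(t-1/2)$.
Hence $f_1(\zeta)$ is bounded for $y\ge0$, and it is $O(e^{2\pi|y|\Re\eta})$ for $y\le0$.
The claim follows from $\theta_1\ge0$ in the first case and from $\theta_0+\theta_1\le\pi$ in the second.

(b) Put $\varrho=|\e(\hbar\zeta)|=e^{-2\pi by}$.
First consider the strip $0\le\Re\zeta'-(1+1/\hbar)/2\le1$. There $\Re\,\e(\hbar\zeta')\le0$.
The function $f_1(\zeta')/(1-\e(\hbar\zeta'))$ grows at most exponentially in the strip, and by \eqref{eq:recurrence} it is bounded by $\sqrt2$ on both edges.
By Phragm\'en--Lindel\"of it is bounded by $\sqrt2$ throughout.

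Now move $\zeta$ into this strip by integer steps, using \eqref{eq:recurrence}. The function $\phi\mapsto\log|1-\varrho e^{\ii\phi}|$ is increasing on $[0,\pi]$, so we can compare the resulting sum of logarithms with an integral. This gives
\begin{equation}\label{eq:riemann}
\log|f_1(\zeta)|\le-\frac1{2\pi\hbar}\int_{\theta_0}^{\pi}\log|1-\varrho e^{\ii\phi}|\,d\phi+C\log\frac{1+\varrho}{\hbar}.
\end{equation}
The error comes from boundedly many terms and intervals at the two ends. For these we use that the integrand is at most $\log(1+\varrho)$, and that each term of the sum is at least $\log\sin\pi\hbar$ because $t\ge1/2$.

Suppose that all $\theta_j>0$ and put $z=\varrho e^{\ii\theta_0}$. The integral in \eqref{eq:riemann} equals $\Im\operatorname{Li}_2(z)$. Its derivative with respect to $\log\varrho$ is $-\arg(1-z)$, which increases from $0$ to $\pi-\theta_0$.
So $\Im\operatorname{Li}_2(z)-\theta_1\log\varrho$ is smallest when the triangle $0,1,z$ has angles $\theta$. There it equals the Bloch--Wigner function of $z$, which is $\vol(\theta)$. Thus
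\[
\int_{\theta_0}^{\pi}\log|1-\varrho e^{\ii\phi}|\,d\phi-\theta_1\log\varrho\ge\vol(\theta),
\]
and by continuity this also holds for zero angles. Since $-\theta_1y/b=\theta_1\log\varrho/2\pi\hbar$, part (b) follows.
\end{proof}

\section{Cyclic sums and the reciprocity law}

\subsection{Cyclic sums and angle structures}

\begin{definition}\label{def:datum}
A \emph{datum} consists of a symmetric integer $r\times r$ matrix $Q$ and vectors $\nu\in\frac12\Z^r$, $s\in\{0,\pm1\}^r$, $\xi\in\R^r$ such that
\begin{equation}\label{eq:background}
(Q\xi)_i=0\ \text{ if }s_i=0,\qquad e^{(Q\xi)_i}(1-e^{s_i\xi_i})=1\ \text{ if }s_i\ne0.
\end{equation}
For coprime $M,N\ge1$ with $N$ even, its \emph{cyclic sum} is
\begin{equation}\label{eq:sum}
Z(N/M)=\sum_{k\in(\Z/M)^r}\omega^{k\cdot Qk/2+\nu\cdot k}\,e^{k\cdot Q\xi/M}\prod_{s_i\ne0}(e^{s_i\xi_i/M};\omega^{s_i})_{k_i},
\end{equation}
where $\omega^a=\e(aN/M)$.
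\end{definition}

Because $N$ is even, $\omega^{1/2}$ is an $M$th root of unity. Together with \eqref{eq:background} this makes the summand periodic. For $M=1$ the sum equals $1$.

\begin{definition}\label{def:angles}
Let $\alpha\in\R^r$ and $\beta=Q\alpha+\nu$. We call $\alpha$ an \emph{angle structure} if $\beta_i=0$ whenever $s_i=0$, and if the triple
\[
\theta^{(i)}=(2\pi\alpha_i,\ 2\pi s_i\beta_i,\ \pi-2\pi\alpha_i-2\pi s_i\beta_i)
\]
is nonnegative whenever $s_i\neq0$. Its \emph{volume} is $V=\sum_{s_i\ne0}\vol(\theta^{(i)})$.
\end{definition}

For the rest of this section we fix a datum with an angle structure of volume $V$. Our goal is the following.

\begin{theorem}\label{thm:sums}
There is an integer $n$ such that, for any even $c_0<\dots<c_n$ with difference set $D$, there is a constant $C$ with
\[
\max_{c\in D}\left|Z\Big(\frac{x}{cx+1}\Big)\right|\ge x^{-C}e^{Vx/2\pi}\,|Z(x)|
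\]
for all rational $x\ge C$ with even numerator.
\end{theorem}

\subsection{The lifted summand}

Define a meromorphic function on $\C^r$ by
\[
F_\hbar(\zeta)=\e\Big(\frac\hbar2\,\zeta\cdot Q\zeta+\nu\cdot\zeta\Big)\prod_{i=1}^rf_{s_i}(\zeta_i).
\]
We usually drop the subscript. Put $w_i=\e(\hbar\zeta_i)$. By \eqref{eq:recurrence},
\begin{align}
\frac{F(\zeta+e_i)}{F(\zeta)}&=R_i(w):=\e\Big(\frac{\hbar Q_{ii}}2+\nu_i\Big)\,w^{Qe_i}\,(1-w_i^{s_i}),\label{eq:shift}\\
\frac{F(\zeta+e_i/\hbar)}{F(\zeta)}&=\e\Big(\frac{Q_{ii}/2+\nu_i}{\hbar}+(Q\zeta)_i\Big)\,(1-\e(s_i\zeta_i)),\label{eq:dualshift}
\end{align}
where the last factor is omitted if $s_i=0$. Each $R_i$ is a Laurent polynomial, and it depends only on $\hbar$ modulo $2$.

\begin{lemma}\label{lem:lattice}
Let $\hbar=M/N$ with $M,N$ as in Definition~\ref{def:datum}, and put $\lambda=\xi/2\pi\ii M$.
\begin{enumerate}
\item[(a)] On $\lambda+\Z^r+\hbar^{-1}\Z^r$ the function $F$ is finite, nonzero and $N\Z^r$-periodic.
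\item[(b)] For $k,l\in\Z^r$ the ratio $F(\lambda+l+k/\hbar)/F(\lambda+l)$ is the $k$th term of \eqref{eq:sum}.
\item[(c)] $|F(\lambda)|\asymp(MN)^{|s|/2}$, uniformly in $M$ and $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The zeros and poles of $f_{\pm1}$ are real, whereas $\Im\lambda_i\ne0$ if $s_i\neq0$, by \eqref{eq:background}. Iterating \eqref{eq:shift} gives
\[
F(u+Ne_i)/F(u)=\e\big(M(Qu)_i+MNQ_{ii}/2+N\nu_i\big)\,(1-\e(s_iMu_i)).
\]
For $u$ in our set $Mu\equiv\xi/2\pi\ii$ modulo $\Z^r$, so the right side is $1$ by \eqref{eq:background}. Part (b) follows by iterating \eqref{eq:dualshift}, and part (c) follows from \eqref{eq:axis}.
\end{proof}

In the same setting define, for $a\in\Z^r$,
\[
T_a(\hbar)=\sum_{l\in(\Z/N)^r}\frac{F(\lambda)}{F(\lambda+l)}\,\e(\hbar\,a\cdot(\lambda+l)).
\]
Replacing $\hbar$ by $\hbar+2$ changes neither $N$, nor the numbers $\e(\hbar(\lambda_i+l_i))=e^{\xi_i/N}\e(\hbar l_i)$, nor the $R_i$. Therefore
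\begin{equation}\label{eq:periodic}
T_a(\hbar+2)=T_a(\hbar).
\end{equation}

The angle structure tells us where $F$ is small. We use coordinates
\begin{equation}\label{eq:coordinates}
\zeta=\alpha/\hbar+t+\ii y/b,\qquad t\in[\tfrac12,4]^r,\quad y\in\R^r.
\end{equation}

\begin{lemma}\label{lem:small}
There is a constant $\kappa_1$, depending only on $Q$, such that:
\begin{enumerate}
\item[(a)] every $b_0>0$ has a complex neighborhood on which $F(\zeta)$ is holomorphic in $b$ and $|F(\zeta)|\le C(b_0)e^{2\pi\kappa_1b_0|y|}$;
\item[(b)] for $0<\hbar\le1/6$ we have $|F(\zeta)|\le\hbar^{-C}e^{-V/2\pi\hbar}e^{2\pi\kappa_1b|y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $\frac\hbar2\zeta\cdot Q\zeta+\nu\cdot\zeta$ that depends on $y$ is
\[
-\tfrac12\,y\cdot Qy+\ii\,\beta\cdot y/b+\ii b\,t\cdot Qy.
\]
The rest is real for real $b$ and locally bounded in $b$.
The first term is real. The second supplies the exponential factors of Lemma~\ref{lem:tetrahedron}, because $\beta_i=0$ when $s_i=0$. The third is $O(|b||y|)$. Now multiply the bounds of that lemma.
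\end{proof}

It is essential that $\kappa_1$ does not depend on $b$. This is what will make the set $A$ below independent of $\hbar$.

\subsection{The reciprocity law}

\begin{theorem}\label{thm:reciprocity}
There are a finite set $A\subset\Z^r$ and real-analytic functions $I_a\colon(0,\infty)\to\C$, $a\in A$, such that
\begin{equation}\label{eq:decay}
I_a(\hbar)=O(\hbar^{-C}e^{-V/2\pi\hbar})\quad\text{as }\hbar\to0,
\end{equation}
and such that for all $\hbar=M/N$ and $\lambda$ as in Lemma~\ref{lem:lattice},
\begin{equation}\label{eq:reciprocity}
F_\hbar(\lambda)\,Z(1/\hbar)=\sum_{a\in A}I_a(\hbar)\,T_a(\hbar).
\end{equation}
\end{theorem}

Poisson summation gives a formula like \eqref{eq:reciprocity} with infinitely many terms. We reduce it to finitely many by a homological argument, for which we need some spaces of Fourier series.

Fix $b>0$ and $\kappa\in\frac12+\Z_{\ge0}$. Let $\E^p_\kappa$ be the space of formal series $h=\sum_{m\in\Z^r}h_m(y)w^m$ whose coefficients are smooth $p$-forms on $\R^r$ satisfying
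\begin{equation}\label{eq:weight}
|\partial^\gamma h_m(y)|\le C_{\gamma,j}(1+|m|)^{-j}\,e^{2\pi b(m\cdot y+\kappa|y|)}
\end{equation}
for all multi-indices $\gamma$ and all $j$. The exterior derivative $d$ acts on the coefficients.
A closed element of $\E^0_\kappa$ has constant coefficients, and \eqref{eq:weight} forces $h_m=0$ if some $|m_i|>\kappa$. So it is a Laurent polynomial of bounded degree.

\begin{lemma}\label{lem:homotopy}
For $p\ge1$ there is a linear map $K_\kappa\colon\E_\kappa^p\to\E_\kappa^{p-1}$ with $dK_\kappa h=h$ whenever $dh=0$.
It acts on each coefficient $h_m$ separately, by integrals that do not depend on $b$. It increases $\sup_y|h_m(y)|e^{-2\pi b(m\cdot y+\kappa|y|)}$ by a factor of at most $C/b$.
\end{lemma}

\begin{proof}
Fix $m$. Let $o_i$ be $0$, $-\infty$ or $+\infty$ according as $|m_i|<\kappa$, $m_i>\kappa$ or $m_i<-\kappa$.
The function $m_iy_i+\kappa|y_i|$ increases at rate at least $1/2$ as $y_i$ moves away from $o_i$.

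Let $K_i$ contract a form with $\partial/\partial y_i$ and integrate the result from $o_i$ to $y_i$. Then $K_i$ preserves \eqref{eq:weight}, and it increases the weighted supremum by a factor of at most $1/\pi b$.
Let $P_i$ be the pullback under $y_i\mapsto0$ if $o_i=0$, and put $P_i=0$ otherwise. It commutes with $d$ and does not increase the weighted supremum.
We have $dK_i+K_id=1-P_i$.
Hence $K_\kappa=\sum_iK_iP_{i-1}\cdots P_1$ satisfies $dK_\kappa+K_\kappa d=1-P_r\cdots P_1$, and the last product kills forms of positive degree.
\end{proof}

Define operators on our series by
\[
(S_ih)(w)=(R_ih)(w_1,\dots,\e(-\hbar)w_i,\dots,w_r).
\]
They commute with $d$, and by \eqref{eq:shift} they commute with each other. They map $\E^p_\kappa$ to $\E^p_{\kappa+\ell}$, where $\ell=1+\max|Q_{ij}|$.
An element $h\in\E^0_\kappa$ defines a function on $\C^r$ by
\[
h\langle u\rangle=\sum_mh_m(b\,\Im u)\,\e(\hbar\,m\cdot u),
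\]
and
\begin{equation}\label{eq:S}
(S_ih)\langle u+e_i\rangle=\frac{F(u+e_i)}{F(u)}\,h\langle u\rangle.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:reciprocity}]
Fix $\kappa\in\frac12+\Z$ with $\kappa\ge\kappa_1+1$.

\emph{Step 1: Fourier series.}
For a smooth function $\chi$ with compact support in $(1,3)^r$ put
\[
H[\chi]=\sum_mh_m(y)w^m,\qquad h_m(y)=\hbar^r\int\chi(t)F(\zeta)\,\e(-\hbar\,m\cdot\zeta)\,dt,
\]
with $\zeta$ as in \eqref{eq:coordinates}. Since $F$ is holomorphic there, integration by parts gives
\begin{equation}\label{eq:CR}
\partial_{y_i}H[\chi]=-(\ii/b)\,H[\partial_{t_i}\chi].
\end{equation}
Note that $|\e(-\hbar\,m\cdot\zeta)|=e^{2\pi b\,m\cdot y}$. By Cauchy's estimates the derivatives of $F$ also obey the bound of Lemma~\ref{lem:small}(a), so repeated integration by parts shows that $H[\chi]\in\E_\kappa^0$.
Poisson summation gives
\begin{equation}\label{eq:poisson}
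H[\chi]\langle u\rangle=\sum_{k\in\Z^r}\chi\big(\Re u+(k-\alpha)/\hbar\big)\,F(u+k/\hbar).
\end{equation}
By \eqref{eq:shift}, translating $\chi$ by $e_i$ replaces $H[\chi]$ with $S_iH[\chi]$.

\emph{Step 2: reduction to a Laurent polynomial.}
Choose a smooth $\rho$ with compact support in $(1,2)$ and integral $1$, and let $\sigma(t)=\int_{t-1}^t\rho$. Then
\[
\sigma'(t)=\rho(t)-\rho(t-1),\qquad\sum_{l\in\Z}\sigma(t+l)=1.
\]
For $U\subset\{1,\dots,r\}$ put $\chi_U(t)=\prod_{i\in U}\rho(t_i)\prod_{i\notin U}\sigma(t_i)$. For $i\notin U$, equation \eqref{eq:CR} becomes
\[
\partial_{y_i}H[\chi_U]=-(\ii/b)(1-S_i)H[\chi_{U\cup\{i\}}].
\]
Tensor our spaces with the exterior algebra of $\C^r$. Let $\iota_i$ be contraction with the $i$th dual basis vector and put $\delta=\sum_i(1-S_i)\otimes\iota_i$. Then $\delta^2=0$ and $d\delta=\delta d$. The elements
\[
H_p=(-\ii/b)^p\sum_{|U|=p}H[\chi_U]\,dy_U\otimes e_U\in\E_\kappa^p\otimes\textstyle\bigwedge^p\C^r
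\]
satisfy $dH_p=\delta H_{p+1}$ by the previous display. Define
\begin{equation}\label{eq:zigzag}
G_r=H_r,\qquad G_p=H_p-\delta KG_{p+1}\quad(p=r-1,\dots,0).
\end{equation}
Here $G_p$ has coefficients in $\E^p_{\kappa+(r-p)\ell}$, and $K$ is the map of Lemma~\ref{lem:homotopy} for the space on which it acts.

Each $G_p$ is closed. This is clear for $p=r$. If $G_{p+1}$ is closed then $dG_p=\delta(H_{p+1}-G_{p+1})$, which vanishes because $H_{p+1}-G_{p+1}$ lies in the image of $\delta$.
In particular $G_0$ is a Laurent polynomial:
\[
G_0=\sum_{a\in A}I_a(\hbar)\,w^a,\qquad A=\{a\in\Z^r:\max|a_i|<\kappa+r\ell\}.
\]
This defines $I_a(\hbar)$ for every $\hbar>0$.

\emph{Step 3: analyticity and decay.}
Each coefficient of $S_ih$ is a combination of at most two coefficients of $h$. The multipliers are entire in $\hbar$ and have absolute value $1$ for real $\hbar$.
Expand \eqref{eq:zigzag} and evaluate at $y=0$. We see that $I_a$ is obtained from a fixed finite set of coefficients $h_m$ of the $H[\chi_U]$ by finitely many operations. Each operation multiplies by such a multiplier or by $\ii/b$, or applies one of the $b$-independent maps $K$.

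Lemma~\ref{lem:small}(b) and Lemma~\ref{lem:homotopy} now give \eqref{eq:decay}.
Next fix $b_0>0$. For complex $b$ close enough to $b_0$, Lemma~\ref{lem:small}(a) shows that these finitely many $h_m(y)$ are holomorphic in $b$ and bounded by $Ce^{2\pi b_0(m\cdot y+\kappa|y|)}$. Here we use $\kappa\ge\kappa_1+1$ to absorb the factor $e^{2\pi(b-b_0)m\cdot y}$.
All the integrals therefore converge uniformly, and $I_a$ is holomorphic near $b_0$.

\emph{Step 4: rational $\hbar$.}
Let $\hbar=M/N$. For a series $h$ of $0$-forms put
\[
\tau(h)=\sum_{l\in(\Z/N)^r}\frac{F(\lambda)}{F(\lambda+l)}\,h\langle\lambda+l\rangle.
\]
This is well defined by Lemma~\ref{lem:lattice}(a), and $\tau(S_ih)=\tau(h)$ by \eqref{eq:S}. So $\tau$ kills the image of $\delta$, and
\[
\tau(H[\chi_\emptyset])=\tau(G_0)=\sum_{a\in A}I_a(\hbar)T_a(\hbar).
\]
On the other hand, let $z_k$ be the $k$th term of \eqref{eq:sum}. By \eqref{eq:poisson} and Lemma~\ref{lem:lattice}(b),
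\[
\tau(H[\chi_\emptyset])=F(\lambda)\sum_{k\in\Z^r}z_k\sum_{l\in\{0,\dots,N-1\}^r}\chi_\emptyset\big(l+(k-\alpha)/\hbar\big).
\]
Adding $Me_i$ to $k$ preserves $z_k$ and shifts the argument of $\chi_\emptyset$ by $Ne_i$.
Thus each residue class of $k$ modulo $M$ is weighted by the sum of all integer translates of $\chi_\emptyset$, which is $1$. The result is $F(\lambda)Z(N/M)$.
\end{proof}

\subsection{Recovering the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Let $I(\hbar)=(I_a(\hbar))_{a\in A}$ and $n=|A|$. The $n+1$ vectors $I(\hbar+c_j)$ are linearly dependent for every $\hbar>-c_0$.
Let $i$ be the largest index for which $I(\hbar+c_i),\dots,I(\hbar+c_n)$ are dependent for every $\hbar>-c_i$.
Taking $M=1$ in \eqref{eq:reciprocity} shows that $I$ is not identically zero, so $i<n$. Put $m=n-i$ and $d_j=c_{i+j}-c_i\in D$.

By the choice of $i$, the matrix with columns $I(\hbar+d_1),\dots,I(\hbar+d_m)$ has an $m\times m$ minor $\Delta(\hbar)$ that is not identically zero.
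Its entries are analytic on $(-d_1,\infty)$, and this interval contains $0$. So they are bounded near $0$, and $|\Delta(\hbar)|\ge\hbar^C$ for small $\hbar>0$.
For such $\hbar$ the columns are independent and $I(\hbar)$ lies in their span. Cramer's rule and \eqref{eq:decay} give
\begin{equation}\label{eq:dependence}
I(\hbar)=\sum_{j=1}^mp_j(\hbar)\,I(\hbar+d_j),\qquad p_j(\hbar)=O(\hbar^{-C}e^{-V/2\pi\hbar}).
\end{equation}

Now let $x=N/M$ be large, with $N$ even, and put $\hbar=1/x$. Pair \eqref{eq:dependence} with the vector $(T_a(\hbar))$.
The $d_j$ are even, so by \eqref{eq:periodic} this vector equals $(T_a(\hbar+d_j))$. Hence \eqref{eq:reciprocity} applies to every term:
\[
F_\hbar(\lambda)\,Z(x)=\sum_{j=1}^mp_j(1/x)\,F_{\hbar+d_j}(\lambda_j)\,Z\Big(\frac{x}{d_jx+1}\Big),
\]
where $\lambda_j=\xi/2\pi\ii(M+d_jN)$. By Lemma~\ref{lem:lattice}(c) we have $|F_{\hbar+d_j}(\lambda_j)/F_\hbar(\lambda)|\asymp(1+d_jx)^{|s|/2}$. The theorem follows.
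\end{proof}

\section{The Kashaev invariant of a hyperbolic link}\label{sec:links}

\subsection{The state sum}

Triangulations are allowed to have multiple edges and faces. A \emph{Hamiltonian triangulation} of $(S^3,L)$ is a triangulation of $S^3$ in which every edge has distinct endpoints and $L$ is a union of edges containing every vertex.

The \emph{angle equations} have one unknown for each pair of opposite edges of each tetrahedron. They require the sum to be $\pi$ on each tetrahedron, $0$ around each edge of $L$, and $2\pi$ around every other edge.
A nonnegative solution is an \emph{angle structure}. Its volume is the sum of $\vol(\theta)$ over the tetrahedra.
A \emph{charge} is an integer vector $\gamma$ such that $\pi\gamma$ is a solution. Charges always exist \cite[Section 4]{BB04}.

We recall the state sum of Kashaev \cite{K94} in the form given by Baseilhac and Benedetti, for the trivial representation.
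Fix a charge and label the vertices by distinct real numbers.
Number the vertices of each tetrahedron so that their labels are $x_0<x_1<x_2<x_3$, and let $\epsilon=\pm1$ compare this order with the orientation.
The edge pairs $\{01,23\}$, $\{12,03\}$, $\{02,13\}$ are numbered $0,1,2$.
For odd $M>1$ let $\omega=\e(1/M)$ and $\omega^{1/2}=\omega^{(M+1)/2}$. For each tetrahedron put
\[
z=\frac{(x_2-x_1)(x_3-x_0)}{(x_2-x_0)(x_3-x_1)}\in(0,1),\quad u=z^{1/M}\omega^{-\epsilon\gamma_0/2},\quad v=(1-z)^{1/M}\omega^{\epsilon\gamma_1/2}.
\]
These roots correspond to the flattening whose log-branches are real. With $g(u)=\prod_{j=1}^{M-1}(1-u\omega^{-j})^{j/M}$ define
\[
\psi_{1}(j)=\frac{g(u)}{g(1)}\,\frac{v^j}{(\omega u;\omega)_j},\qquad
\psi_{-1}(j)=\frac{1-u^M}{M(1-u)}\,\frac{g(1)}{g(u)}\,\frac{(u;\omega)_j}{v^j}.
\]
A \emph{state} assigns an element of $\Z/M$ to each face. If $a_i$ is its value on the face opposite vertex $i$, the tetrahedron has weight $0$ unless $a_0-a_1+a_2=0$, in which case the weight is
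\begin{equation}\label{eq:weightBB}
(u^{-\gamma_1}v^{-\gamma_0})^{(M-1)/2}\,\omega^{\epsilon(a_0a_3+a_3^2/2)}\,\psi_\epsilon(a_2-a_3).
\end{equation}

\begin{theorem}[{\cite{BB04,BB05} and \cite[Theorem 1.1]{BB11}}]\label{thm:BB}
For a Hamiltonian triangulation with $n_0$ vertices, the sum over states of the product of the weights equals $M^{n_0-2}\langle L\rangle_M$ up to a $2M$th root of unity.
\end{theorem}

Depending on orientation conventions, $L$ may have to be replaced here by its mirror image. This does not affect $|\J_L|$.

\begin{proposition}\label{prop:datum}
Suppose a Hamiltonian triangulation of $(S^3,L)$ has an angle structure of volume $V$. Then there are a datum with an angle structure of volume $V$ and an integer $m_0$ such that
\[
|\J_L(N/M)|\asymp M^{m_0}\,|Z(N/M)|
\]
uniformly for coprime $M,N\ge1$ with $N$ even.
\end{proposition}

\begin{proof}
\emph{The datum.}
Choose the vertex labels to be algebraically independent. Take one variable $a$ for each face and three variables $k,\mu,p$ for each tetrahedron.
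Put $s=-\epsilon$ for the variables $k$, and $s=0$ for all others.
Define $Q$ and $\nu$ by declaring that the exponent of $\omega$ in \eqref{eq:sum} is the sum over tetrahedra of
\begin{equation}\label{eq:action}
\epsilon\big[a_0a_3+\tfrac12a_3^2+\mu(a_0-a_1+a_2)+p(a_2-a_3)\big]+pk-\tfrac12\gamma_0p-\tfrac12\epsilon\gamma_1k.
\end{equation}

Let $\eta$ be a real function on the edges. In each tetrahedron let $\eta_0,\eta_1,\eta_2$ be its sums over the three pairs of opposite edges. Define a vector $\xi(\eta)$ by putting $a=\eta_{jl}-\eta_{il}$ on the face with vertices $i<j<l$, and
\[
k=\epsilon(\eta_1-\eta_2),\qquad\mu=\eta_{02}-\eta_{23},\qquad p=\eta_0-\eta_2.
\]
Differentiate the quadratic part of \eqref{eq:action} at this vector. The derivatives in $\mu$ and $p$ vanish and the derivative in $k$ is $p$. Those in $a_0,\dots,a_3$ are
\[
\epsilon(\eta_{12}-\eta_{23}),\quad-\epsilon(\eta_{02}-\eta_{23}),\quad\epsilon(\eta_{01}-\eta_{13}),\quad-\epsilon(\eta_{01}-\eta_{12}).
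\]
Thus the face $i<j<l$ receives $\pm(\eta_{ij}-\eta_{jl})$, with the sign of its boundary orientation, and the contributions from its two sides cancel. So $Q\xi(\eta)$ has entry $\eta_0-\eta_2$ at each variable $k$, and $0$ elsewhere.

Take $\xi=\xi(\eta)$ for $\eta_{ij}=-\log|x_i-x_j|$. At a variable $k$ we get $e^{s\xi_k}=z$ and $e^{(Q\xi)_k}=1/(1-z)$. Hence \eqref{eq:background} holds.

\emph{The angle structure.}
Let $\alpha^0$ have entry $\gamma_0/2$ at each variable $k$, and $0$ elsewhere. For $\alpha=\alpha^0+\xi(\eta)$ the vector $\beta=Q\alpha+\nu$ vanishes at all variables with $s=0$. The triples of Definition~\ref{def:angles} are $\pi\gamma+2\pi\Theta(\eta)$, where on each tetrahedron
\[
\Theta(\eta)=\epsilon\,(\eta_1-\eta_2,\ \eta_2-\eta_0,\ \eta_0-\eta_1).
\]
So it is enough to show that every solution of the homogeneous angle equations has the form $\Theta(\eta)$. This is due to Neumann \cite{N}, and we include the short argument.

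Let $n_3$ be the number of tetrahedra. On the $2n_3$-dimensional space of triples with sum zero, consider the symplectic form $\langle\theta,\theta'\rangle=\sum\epsilon(\theta_0\theta'_1-\theta_1\theta'_0)$.
We have $\langle\theta,\Theta(\eta)\rangle=-\sum(\theta_0\eta_0+\theta_1\eta_1+\theta_2\eta_2)$. Hence the homogeneous solutions form the orthogonal complement of the image of $\Theta$.
The image is isotropic, since
\[
\langle\Theta(\eta),\Theta(\eta')\rangle=\xi(\eta')\cdot Q\xi(\eta)-\xi(\eta)\cdot Q\xi(\eta')=0.
\]
If $\Theta(\eta)=0$, then $h_i=(\eta_{ij}+\eta_{il}-\eta_{jl})/2$ is the same for all faces at a vertex $i$, and $\eta_{ij}=h_i+h_j$. So the kernel has dimension at most $n_0$.
There are $n_0+n_3$ edges because $S^3$ has Euler characteristic zero. The image is therefore Lagrangian and equals its orthogonal complement.

\emph{The sum.}
The case $M=1$ is trivial, so let $M>1$. In \eqref{eq:weightBB} define $k\in\Z/M$ by $\epsilon(a_2-a_3)+k=\gamma_0/2$, so that $u\omega^{a_2-a_3}=z^{1/M}\omega^{sk}$.
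For either sign of $\epsilon$, increasing $k$ by one multiplies $\psi_\epsilon$ by $(1-z^{1/M}\omega^{sk})/v$. Therefore
\[
\psi_\epsilon(a_2-a_3)=\psi^0_\epsilon\cdot\omega^{-\epsilon\gamma_1k/2}\,(1-z)^{-k/M}\,(z^{1/M};\omega^s)_k,
\]
where $\psi_\epsilon^0$ is the value at $k=0$.
Impose the two linear relations of each tetrahedron by summing over $\mu$ and $p$, with a factor $M^{-1}$ for each.
The state sum becomes the right side of \eqref{eq:sum}, with $\omega=\e(1/M)$, multiplied by
\begin{equation}\label{eq:prefactor}
M^{-2n_3}\prod(u^{-\gamma_1}v^{-\gamma_0})^{(M-1)/2}\,\psi^0_\epsilon.
\end{equation}

The differences of vertex labels are distinct primes in the polynomial ring that the labels generate over $\overline\Q$. By Kummer theory, the field generated by the labels and the real roots $|x_i-x_j|^{1/M}$ is linearly disjoint from $\overline\Q$.
So some automorphism of $\C$ fixes this field and sends $\e(1/M)$ to $\e(N/M)$. Applying it to Theorem~\ref{thm:BB} turns the sum into $Z(N/M)$ and the invariant into $\J_L(N/M)$, up to a root of unity.

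It remains to estimate the image of \eqref{eq:prefactor}. The powers of $u$ and $v$ have absolute value $\asymp1$.
From $g(\omega u)^M=g(u)^M(1-u^M)/(1-\omega u)^M$ we get, up to $M$th roots of unity,
\[
\psi_1^0=\frac{g(z^{1/M})}{g(1)},\qquad\psi^0_{-1}=\vartheta\,\frac{g(1)}{g(z^{1/M})},\qquad\text{where }\vartheta=\frac{1-z}{M(1-z^{1/M})}\in[z,1].
\]
For real $y$ and any primitive $\omega$, pairing the factors $j$ and $M-j$ gives $|g(y)|^2=\prod_{j=1}^{M-1}|1-y\omega^j|$. So the image of $\psi^0_{\pm1}$ has absolute value $\vartheta^{1/2}\asymp1$.
\end{proof}

\subsection{A Hamiltonian triangulation of full volume}\label{sec:bricks}

An ideal triangulation of $S^3\setminus L$ typically has edges that join a cusp to itself, whereas a Hamiltonian triangulation has no loops.
We break each cusp into many vertices by paving it with small bricks. All the tetrahedra that this creates have volume zero.

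\begin{proposition}\label{prop:bricks}
Let $L$ be a hyperbolic link. There is a link $L'$, obtained by adding meridian circles to $L$, such that $(S^3,L')$ has a Hamiltonian triangulation with an angle structure of volume $\Vol(L)$.
\end{proposition}

\begin{proof}
We work with dual polyhedra \cite{Mat}. A simple $2$-polyhedron in $S^3$ whose strata are open cells and whose complement is a union of open balls is dual to a triangulation.
Its vertices correspond to tetrahedra and its $2$-cells to edges. Dihedral angles sit at the corners of the $2$-cells, and we think of them as exterior angles.

\emph{Step 1: the Ford spine.}
Remove disjoint horoball neighborhoods of the cusps to get the link exterior $X$. Its boundary is a union of Euclidean tori.
Let $\Sigma_0$ be the set of points with more than one shortest path to $\partial X$. It is dual to the Epstein--Penner decomposition into convex ideal polyhedra \cite{EP}.
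Following geodesics orthogonal to $\partial X$ defines a locally injective map $\pi_0\colon\partial X\to\Sigma_0$ whose mapping cylinder is $X$.

The preimage of a $2$-cell consists of two convex Euclidean polygons. They are identified by an isometry, because the cell lies in the plane of symmetry of two horoballs.
The exterior angles of the polygons are the dihedral angles of the polyhedra along the dual edge.

Subdivide each polyhedron into ideal tetrahedra by coning from a vertex. Where the two subdivisions of a face disagree, insert flat tetrahedra, with angles $0,0,\pi$, as in \cite{PP}.
We obtain an ideal triangulation with nonnegative angles, total angle $2\pi$ at each edge, and volume $\Vol(L)$.

Its dual spine $\Sigma$ differs from $\Sigma_0$ only in an arbitrarily thin neighborhood of the $1$-skeleton, and we place all its vertices close to vertices of $\Sigma_0$.
Along an edge of $\Sigma_0$ dual to a $j$-gon, the $j$-pronged cross-section is replaced by a trivalent tree.
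So each new $2$-cell either lies near a vertex of $\Sigma_0$, or is a thin \emph{strip} along an edge, dual to a diagonal of the $j$-gon.
The angles at either end of a strip add up to $\pi$, since they fill one side of the plane of the $j$-gon.

\emph{Step 2: bricks.}
Cut each torus of $\partial X$ into at least three annuli, called \emph{rows}, by closed geodesics parallel to the meridian.
Cut each row into at least three rectangles, called \emph{bricks}, by perpendicular segments, called \emph{joints}. Give all joints distinct endpoints, so that we have a trivalent graph $B\subset\partial X$.
Make the bricks so small that $\pi_0$ is injective on a neighborhood of each.

After a generic choice of $B$ and a small $C^1$ perturbation, $\pi_0(B)$ is in general position. This means that it misses the vertices of $\Sigma_0$ and crosses the edges transversely at distinct points. Its self-intersections are transverse double points inside $2$-cells. The vertices of $B$ avoid all these special points.
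Take the neighborhood in Step 1 so thin that $B$ crosses each strip in disjoint arcs from one long side to the other.

When we measure angles we use the \emph{unperturbed} directions of the segments of $B$. There are finitely many directions involved, so for a small perturbation an exterior angle in $[0,\pi]$ is still measured as an angle in $[0,\pi]$.
The total turning around a closed curve is unchanged, because the discrepancies in direction cancel in the sum.

Add to $\Sigma$ a \emph{wall} $e\times[0,1]$ in the mapping cylinder over each edge $e$ of $B$. The complement of the resulting simple polyhedron in $X$ has one component for each brick.
The walls cut the $2$-cells of $\Sigma$ into \emph{pieces}. These are discs, because every component of the part of $B$ in a polygon reaches the boundary of that polygon.
The two sides of a piece face different bricks, by the injectivity of $\pi_0$.

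\emph{Step 3: angles in the exterior.}
The polyhedron has four kinds of vertices.
\begin{enumerate}
\item At a vertex of $\Sigma$ we keep the angles of Step 1.
\item Where $B$ crosses an edge of $\Sigma$, the four corners seen on $\partial X$ get their exterior angles $\phi,\pi-\phi,\phi,\pi-\phi$. The wall and the third sheet of $\Sigma$ get $0$. We use the same $\phi$ at all the crossings that come from one crossing with an edge of $\Sigma_0$.
\item At a double point, the four corners in $\Sigma$ get their exterior angles $\phi,\pi-\phi,\phi,\pi-\phi$. The two walls get $0$.
\item At the end of a joint, the three corners in $\Sigma$ get their exterior angles $\pi/2,\pi/2,0$. The wall over the joint gets $0$ and the other two walls get $\pi/2$.
\end{enumerate}
In each case opposite corners have equal angles and the three values add up to $\pi$. Only tetrahedra of the first kind can have nonzero volume.

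A piece of a polygon has total angle $2\pi$, this being the total turning of its boundary.
An arc across a strip contributes $\phi+(\pi-\phi)=\pi$ to the piece on either side, and so does each end of the strip. Hence the pieces of a strip also have total angle $2\pi$. The remaining $2$-cells of $\Sigma$ are unchanged.
So far a wall has total angle $0$ if it lies over a joint, and $\pi$ otherwise.

\emph{Step 4: the solid tori.}
Consider one boundary torus, with the triangulation dual to $B$. Its vertices are the bricks.
The edges dual to joints form cyclically ordered meridian circles $C_i$, one for each row. Call the other edges \emph{cross edges}.
Let $A_i$ be the annulus between $C_i$ and $C_{i+1}$. Each of its triangles has two cross edges and one edge on a circle.

Put vertices $v_i$ on the corresponding component of $L$. Triangulate its tubular neighborhood by the cones $v_i*A_i$ and the joins $[v_{i-1},v_i]*C_i$.
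The dual polyhedron of this triangulation meets the torus in $B$. Together with the polyhedron of Step 2 it is dual to a triangulation of $S^3$.
Let $L'$ be the union of $L$ and all the circles $C_i$. It contains every vertex, and no edge is a loop.

Each new tetrahedron has exactly one edge on a circle. Give angle $0$ to that edge and its opposite, and $\pi/2$ to the other four.
Then all edges of $L'$ have total angle $0$.
A cross edge receives $\pi$ from the exterior and $\pi/2$ from each of two cone tetrahedra.
An edge from $v_i$ to a brick $w$ receives $\pi/2$ from each of two join tetrahedra. It also receives $\pi/2$ from the cones over the two triangles of $A_i$ whose circle edge contains $w$, and $0$ from the other cones.
Thus every edge outside $L'$ has total angle $2\pi$. The volume is still $\Vol(L)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
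Let $L'$ be as in Proposition~\ref{prop:bricks}. Adding a meridian circle is a connected sum with a Hopf link, which multiplies $|\J_L(N/M)|$ by $M$.
By Proposition~\ref{prop:datum} there are therefore a datum with an angle structure of volume $\Vol(L)$ and an integer $m_1$ such that $|\J_L(N/M)|\asymp M^{m_1}|Z(N/M)|$.
The denominators of $x/(cx+1)$ and $x$ have ratio $cx+1$. So \eqref{eq:main} follows from Theorem~\ref{thm:sums} after increasing $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Take $x=N$ in \eqref{eq:main}. Some $c\in D$ attains the maximum for infinitely many $N$, so every difference set $D$ contains a $c$ with $v_c(L)\ge\Vol(L)$.
Suppose that arbitrarily long intervals contained no such $c$. Starting from $c_0=0$, we could choose even $c_j>c_{j-1}$ so that $[c_j-c_{j-1},c_j]$ lies in one of these intervals. Then $D$ would contain no such $c$, a contradiction.

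(b) Take $D=\{2,4,\dots,2n\}$. For every large even $N$, one of the orders $M=cN+1$ with $c\in D$ has the required property, for any fixed $\delta<\Vol(L)/4\pi n$. Each $M$ arises in this way at most $n$ times.

(c) By Galois conjugation $\J_L=\J_{4_1}$. Zagier's conjecture holds for $4_1$ \cite[Theorem 1]{BD}, so $v_c(L)\le\Vol(4_1)$ for all $c$. Part (a) gives $\Vol(L)\le\Vol(4_1)$.
By \cite{CM} the only orientable cusped hyperbolic manifolds with volume this small are the figure-eight knot complement and its sibling.
The sibling has torsion in its first homology, and knots are determined by their complements \cite{GL}.
\end{proof}

\end{document}
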